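\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\up}{\underline{p}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\lsh}{\preccurlyeq}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
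\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of fixed vectors]{On the growth of fixed vectors for representations of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11F70, 11F75}
\keywords{Congruence Subgroups, Gelfand-Kirillov Dimension, Local Arthur Packets, Aubert-Zelevinsky Duality, Limit Multiplicities}

\begin{abstract}
In this paper, we bound the dimension of the space of vectors fixed by a principal congruence subgroup, uniformly in the representation. Dalal, Gerbelli-Gauthier and Marshall conjectured that the Gelfand-Kirillov dimension gives such a bound for every reductive $p$-adic group. We show that this fails for $\Sp_4$. Then, for all quasi-split symplectic and special orthogonal groups and all $p$, we prove a uniform bound whose exponent is read from the $L$-parameter of the Aubert-Zelevinsky dual. For local Arthur packets we prove matching upper and lower bounds. As an application, we bound multiplicities of cohomological representations of orthogonal groups in congruence towers.
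\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field of cardinality $q$. Let $G$ be the group of $F$-points of a connected reductive group, and let $K_k$ be a principal congruence subgroup of level $k$. If $\pi$ is an irreducible admissible representation of $G$, the local character expansion shows that $\dim \pi^{K_k}$ has order $q^{k\,d_{GK}(\pi)}$ as $k\to\infty$. Here the Gelfand-Kirillov dimension $d_{GK}(\pi)$ is half the largest dimension of an orbit in the wavefront set of $\pi$. This says nothing when $\pi$ varies with $k$, as it does when one counts automorphic forms of growing level. Bernstein's uniform admissibility theorem (\cite{Ber74}) applies to all $\pi$ at once, but it does not distinguish small representations from large ones.

Building on \cite{Lap19, MS19}, Dalal, Gerbelli-Gauthier and Marshall proved the following statement for $\GL_N(F)$ and conjectured it in general.

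\begin{conj}[{\cite[Conjecture 1.3.1]{DGM25}}]\label{conj DGM}
Let $K_k$ be the Moy-Prasad subgroups at a point of the building of $G$. For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, for all irreducible $\pi$ and all $k\geq 1$,
\[ \dim \pi^{K_k}\leq C_\epsilon\, q^{k(d_{GK}(\pi)+\epsilon)}. \]
\end{conj}

The conjecture cannot hold for a non-abelian anisotropic group, whose irreducible representations have finite but unbounded dimension. The obstruction persists for split groups.

\begin{prop}\label{prop false}
Conjecture \ref{conj DGM} is false for $\Sp_{2n}(F)$ if $n\geq 2$ and $p$ is large.
\end{prop}

The real problem is thus to find the correct exponent, and in this paper we solve it for classical groups. From now on, $G$ is a quasi-split symplectic or special orthogonal group, and $p$ is arbitrary. Let $\widehat\pi$ be the Aubert-Zelevinsky dual of $\pi$, let $\OO_{\phi_{\widehat\pi}}$ be the nilpotent orbit attached to the $\SL_2(\BC)$ of its $L$-parameter, and let $d_{BV}$ be the Barbasch-Vogan duality. Hazeltine, Liu, Lo and Shahidi (\cite{HLLS24}) and Ciubotaru and Kim (\cite{CK25}) conjectured that $d_{BV}(\OO_{\phi_{\widehat\pi}})$ bounds the wavefront set of $\pi$. Put
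\[ d(\pi):=\tfrac12\dim d_{BV}(\OO_{\phi_{\widehat\pi}}). \]
For $\GL_N(F)$ this number equals $d_{GK}(\pi)$. Our first main result is that it is the one which survives for classical groups.

\begin{thm}\label{thm main irr}
For every $\epsilon>0$, all irreducible representations $\pi$ of $G$ and all $k\geq1$,
\[ \dim\pi^{K_k}\ll_{G,\epsilon} q^{k(d(\pi)+\epsilon)}. \]
\end{thm}

Our second main result gives the size of every local Arthur packet $\Pi_\psi$ at every level, apart from a window of bounded length. Let $\OO_\psi$ be the orbit attached to the Arthur-$\SL_2(\BC)$, and put $d(\psi):=\frac12\dim d_{BV}(\OO_\psi)$. Let $\pi_\psi$ be the representation of $\GL_N(F)$ attached to $\psi$, and let $\ell(\psi)$ be the least $k\geq 1$ with $\pi_\psi^{K_k}\neq0$.

\begin{thm}\label{thm main packet}
There is a constant $c$, depending only on $G$, such that the following hold for all local Arthur parameters $\psi$ of $G$ and all $\epsilon>0$.
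\begin{enumerate}
\item[(i)] If $k<\ell(\psi)-c$, then $\pi^{K_k}=0$ for all $\pi\in\Pi_\psi$.
\item[(ii)] For all $k\geq 1$, we have $\sum_{\pi\in\Pi_\psi}\dim\pi^{K_k}\ll_{G,\epsilon}q^{k(d(\psi)+\epsilon)}$.
\item[(iii)] If $k\geq\ell(\psi)+c$, then $\sum_{\pi\in\Pi_\psi}\dim\pi^{K_k}\gg_{G,\epsilon}q^{k(d(\psi)-\epsilon)}$.
\end{enumerate}
\end{thm}

In particular, $d(\psi)$ is the largest Gelfand-Kirillov dimension in $\Pi_\psi$. So Conjecture \ref{conj DGM} becomes true, and sharp, once representations are replaced by local Arthur packets. Part (iii) also shows that Theorem \ref{thm main irr} is sharp on the dual of every tempered $L$-packet.

We also obtain bounds for all the coefficients $c_\OO(\pi)$ of the local character expansion. The case of $\GL_N(F)$ is \cite[Corollary 1.2.2]{DGM25}.

\begin{cor}\label{cor coeff}
If $\pi$ is irreducible and $\pi^{K_k}\neq0$, then for every nilpotent orbit $\OO$,
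\[ |c_\OO(\pi)|\ll_{G,\epsilon} q^{k(d(\pi)-\frac12\dim\OO+\epsilon)}. \]
\end{cor}

Our third main result is global. Let $\dot F$ be a totally real field and let $\dot G=\SO(V)$, where $V$ is a quadratic space over $\dot F$ of dimension at least $3$. Fix a lattice in $V$ and \emph{any} finite set $S$ of finite places. For an ideal $\fn$ supported on $S$, let $K(\fn)$ be the principal congruence subgroup of level $\fn$. Let $\pi_\infty$ be an irreducible unitary representation of $\dot G(\dot F\otimes\R)$ with the infinitesimal character of an algebraic representation. Let $m(\pi_\infty,\fn)$ be its multiplicity in the discrete automorphic spectrum at level $K(\fn)$.

Let $\mathcal P(\pi_\infty)$ be the set of partitions $\up$ such that each real component of $\pi_\infty$ lies, up to outer automorphism, in an Adams-Johnson packet whose Arthur-$\SL_2(\BC)$ has partition $\up$. Let $r(\up)$ be the dimension of a Borel subgroup of the centralizer of this $\SL_2(\BC)$ in the dual group.

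\begin{thm}\label{thm global}
We have $m(\pi_\infty,\fn)\ll_\epsilon N(\fn)^{R+\epsilon}$ for all $\fn$ supported on $S$, where
\[ R=\max_{\up\in\mathcal P(\pi_\infty)}\left(\tfrac12\dim d_{BV}(\up)+r(\up)\right). \]
\end{thm}

This is the orthogonal analogue of the exponent conjectured for unitary groups in \cite{DG22}. It has the following geometric consequence.

\begin{cor}\label{cor Betti}
Suppose that $\dot G$ is anisotropic, is $\SO(n,1)$ at one real place, and is compact at the others. Let $X(\fn)$ be the quotient of hyperbolic $n$-space by $\dot G(\dot F)\cap K(\fn)$. For $0<i<(n-1)/2$ and $\fn$ supported on $S$,
\[ \dim H^i(X(\fn),\BC)\ll_\epsilon \mathrm{vol}(X(\fn))^{2i/n+\epsilon}. \]
\end{cor}

Cossutta and Marshall (\cite{CM13}) proved this bound for $i<\lfloor n/2\rfloor/2$ in towers at a good prime. It was extended to $i<n/3$ in \cite{BMM17}. The case of certain groups with $n=4$ is in \cite{EGG23}.

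We now compare the local results with earlier work. Uniform bounds for some non-tempered packets of $\SO_5$ were found in \cite{EGG23} from an explicit description of those packets. For split classical groups and large $p$, Atobe and Ciubotaru (\cite{AC26}) determined the orbits of largest dimension in the wavefront set of a local Arthur packet. This gives the exponent $d(\psi)$ as $k\to\infty$ with $\psi$ fixed. We need that statement for all $p$, and we prove it in \S\ref{sec twisted} by the twisted endoscopic method of \cite{Kon02, Var17, LS26, AC26}. The new point in Theorems \ref{thm main irr} and \ref{thm main packet} is the uniformity.

The proof starts from the key idea of \cite{HLLS24}. One applies the Aubert-Zelevinsky involution to the standard module of $\widehat\pi$, and uses the compatibility of $d_{BV}$ with induction. A suitably normalized dimension of fixed vectors is also compatible with induction, so this reduces Theorem \ref{thm main irr} to anti-tempered representations. As explained in \cite[\S10]{HLLS24}, one cannot in general descend below the anti-discrete series.

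We therefore go up. We add to $\psi$ a second parameter $\psi'$, chosen so that $\psi\oplus\psi'$ is induced. An endoscopic inequality bounds the product of the normalized dimensions for $\psi$ and $\psi'$ by the one for $\psi\oplus\psi'$. Thus a lower bound for $\psi'$ gives an upper bound for $\psi$. The lower bound comes from the fact that, beyond the level of $\psi'$, the relevant trace is a polynomial in $q^k$.

Several ingredients are borrowed. Enlarging a parameter by repeating its summands is a device of Arthur (\cite{Art13}). The rescaling of transfers is due to Ferrari (\cite{Fer07}). The use of positivity of stable characters to count fixed vectors comes from \cite{MS19, GG23}.

\begin{remark}
We use Arthur's classification \cite{Art13}, as completed in \cite{AGIKMS}. Its last outstanding input, the twisted weighted fundamental lemma, is supplied by the recent preprint \cite{HD26}. We do not treat exceptional groups. Our constants depend on $F$, which is why $S$ is fixed in Theorem \ref{thm global}. We prove no global lower bound.
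\end{remark}

The paper is organized as follows. In \S\ref{sec groups}, we fix the groups and normalize dimensions. In \S\ref{sec partitions}, we treat partitions and local character expansions. In \S\ref{sec packets}, we recall local Arthur packets and state the key Lemma \ref{lem key}. In \S\ref{sec twisted}, we compare with $\GL_N(F)$. We prove the local results in \S\ref{sec proofs}, Proposition \ref{prop false} in \S\ref{sec false}, and the global results in \S\ref{sec global}. The key lemma is proved in \S\ref{sec key}.

\section{Groups}\label{sec groups}

We say that $G$ is of type $B$, $C$ or $D$ if it is, respectively, the split group $\SO_{N+1}(F)$ with $N$ even, the group $\Sp_{N-1}(F)$ with $N$ odd, or a quasi-split group $\SO_N^\eta(F)$ with $N$ even and $\eta^2=1$. Thus $N$ is the dimension of the standard representation of the dual group. Trivial groups and tori are allowed. Let $B$ be a Borel subgroup, let $\g$ be the Lie algebra, and put $\nu(G):=\dim G/B$.

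In each Witt tower, fix a maximal lattice in the anisotropic kernel. Let $\Lambda$ be its sum with the standard lattices in the hyperbolic planes. Let $K_0$ be the stabilizer of $\Lambda$, and for $k\geq1$ put
\[ K_k:=G\cap(1+\varpi^k\End(\Lambda)). \]
For $\GL_N(F)$ we use the standard lattice. Then $G=BK_0$, the group $K_k$ is normal in $K_0$, and $K_k$ has an Iwahori factorization for each standard parabolic subgroup $P=MU$. The group $M\cap K_k$ is the product of the groups $K_k$ of the factors of $M$. For large $k$ we have $K_k=\exp(\varpi^kL)$, where $L:=\g\cap\End(\Lambda)$. Using a Moy-Prasad filtration instead shifts $k$ by a bounded amount, which does not affect our results.

By \cite[\S3.9]{BD84}, an irreducible representation has a nonzero $K_k$-fixed vector if and only if its supercuspidal support has a nonzero $M\cap K_k$-fixed vector.

In type $D$, the outer automorphism is given by an isometry of $\Lambda$, and so preserves $K_k$. As in \cite{Art13}, we identify a representation with its outer conjugate and use only test functions invariant under this automorphism.

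For an admissible representation $\pi$, put
\[ D_k(\pi):=\frac{\dim\pi^{K_k}}{|B\backslash G/K_k|}. \]
For large $k$, the denominator is a constant multiple of $q^{k\nu(G)}$. In particular, $D_k(\pi)\ll D_{k+1}(\pi)$.

\begin{lemma}\label{lem induction}
We have $D_k(\Ind_P^G\sigma)=D_k(\sigma)$. Hence $D_k(\tau\rtimes\sigma)=D_k(\tau)D_k(\sigma)$, and $D_k(\tau)$ is unchanged by unramified twists.
\end{lemma}
\begin{proof}
Since $G=PK_0$ and $K_k$ is normal in $K_0$, we have
\[ \dim(\Ind_P^G\sigma)^{K_k}=|P\backslash G/K_k|\cdot\dim\sigma^{M\cap K_k}. \]
Divide this by the same identity for an unramified principal series of $M$.
\end{proof}

Throughout, the implied constants and the integer $c$ are independent of $k$ and of the representations and parameters involved, and $c$ may change from line to line. We write $X_k\lsh Y_k$ if there is a $c$ such that, for every $\epsilon>0$,
\[ X_k\ll_\epsilon q^{\epsilon k}\,Y_{k+c}\qquad(k\geq1). \]

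\section{Partitions and local character expansions}\label{sec partitions}

\subsection{Partitions}
Let $\up=[b_1\geq b_2\geq\cdots]$ be the partition of a nilpotent orbit in the dual group of $G$, and let $\up^*$ be its transpose. Put
\[ \delta(\up):=\nu(G)-\tfrac12\dim d_{BV}(\up),\qquad A(\up):=\sum_i\frac{b_i(b_i-1)}2, \]
\[ o(\up):=b_1-b_2+b_3-\cdots. \]
Note that $o(\up)$ is the number of odd parts of $\up^*$. Write $\up=\up^{\od}\sqcup\up^{\ev}$ according to the parity of the parts. Put $e(\up):=o(\up^{\ev})$ in type $B$, and $e(\up):=o(\up^{\od})$ in types $C$ and $D$. The parts of the other parity have even multiplicities. We say that $\up$ is \emph{pure} if all its parts have the same parity. In that case $e(\up)=o(\up)$.

Recall from \cite[\S6.1]{CM93} that an element of the orbit with partition $\underline\lambda^*$ has a centralizer of dimension
\begin{equation}\label{eq centralizer}
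\tfrac12\Big(\sum_i\lambda_i^2+o(\underline\lambda)\Big)\ \text{ in }\mathfrak{sp},\qquad
\tfrac12\Big(\sum_i\lambda_i^2-o(\underline\lambda)\Big)\ \text{ in }\mathfrak{so}.
\end{equation}

\begin{lemma}\label{lem delta}
We have $\delta(\up\sqcup[b,b])=\delta(\up)+b(b-1)/2$. Moreover,
\[ \delta(\up)=\begin{cases}\frac12A(\up)+\frac14e(\up)&\text{in types $B$ and $D$},\\[2pt] \frac12A(\up)+\frac14(1-e(\up))&\text{in type $C$}.\end{cases} \]
\end{lemma}
\begin{proof}
The number $2\delta(\up)$ is the dimension of the centralizer of an element of $d_{BV}(\up)$, minus the rank. By \cite[Proposition A2(c)]{BV85} and \cite[Lemma 3.9]{HLLS24}, the orbit $d_{BV}(\up\sqcup[b,b])$ is induced from $d_{BV}(\up)$ and the zero orbit of $\mathfrak{gl}_b$. Induction preserves the dimension of centralizers, which gives the first claim.

The proposed formula changes in the same way when $[b,b]$ is added. So we may assume that the parts of $\up$ are distinct, and hence even in type $B$ and odd in types $C$ and $D$. In type $B$, append a zero if the number of parts is even. Then $d_{BV}(\up)=\underline\lambda^*$, where $\lambda_i=b_i-(-1)^i$ in types $B$ and $D$, and $\lambda_i=b_i+(-1)^i$ in type $C$. By \eqref{eq centralizer}, the centralizer has dimension $\frac12(\sum b_i^2+o(\up))$ in types $B$ and $D$, and $\frac12(\sum b_i^2-o(\up))$ in type $C$. The rank is $\lfloor N/2\rfloor$, and the formula follows.
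\end{proof}

\begin{cor}\label{cor delta}\
\begin{enumerate}
\item[(a)] We have $\delta(\up)=\delta(\up^{\od})+\delta(\up^{\ev})$. If $\up$ is of type $C$, then $\up^{\ev}$ is regarded as of type $D$.
\item[(b)] In types $B$ and $D$, we have $\delta(\up\sqcup\up')\leq\delta(\up)+\delta(\up')$. If all multiplicities in $\up'$ are even, then equality holds and $\delta(\up')=\frac12A(\up')$.
\item[(c)] In type $C$, we have $\delta(\up)+\delta(\up\sqcup[1])=A(\up)$, where $\up\sqcup[1]$ is regarded as of type $D$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) is immediate. For Part (b), use $(\up\sqcup\up')^*=\up^*+(\up')^*$ and count odd parts. For Part (c), the number of odd parts of $\up$ is odd, so $e(\up\sqcup[1])=e(\up)-1$.
\end{proof}

\subsection{Local character expansions}
For irreducible $\pi$ and $X$ near $0$, we have
\begin{equation}\label{eq LCE}
\Theta_\pi(\exp X)=\sum_\OO c_\OO(\pi)\widehat\mu_\OO(X).
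\end{equation}
The germs of the $\widehat\mu_\OO$ are linearly independent, and $\widehat\mu_\OO(t^2X)=|t|^{-\dim\OO}\widehat\mu_\OO(X)$ (\cite{HC99}). If $\OO$ is maximal among the orbits with $c_\OO(\pi)\neq0$, then $c_\OO(\pi)$ is a positive integer for the usual normalization of measures (\cite{MW87, Var14}).

We need a range of validity which is uniform in $\pi$, for every $p$. It follows by keeping track of scaling in the argument of Howe and Harish-Chandra.

\begin{lemma}\label{lem uniform LCE}
There is a lattice $\Omega\subset\g$ such that \eqref{eq LCE} holds on $\varpi^k\Omega$ for all $k\geq1$ and all irreducible $\pi$ with $\pi^{K_k}\neq0$.
\end{lemma}
\begin{proof}
We may assume that $k$ is large. Fix an invariant open and closed set $\mathcal V\supset L$ on which the eigenvalues are bounded. Consider the invariant distributions
\[ T_{\pi,k}(Z):=1_{\mathcal V}(Z)\,\Theta_\pi(\exp\varpi^kZ),\qquad \pi^{K_k}\neq0. \]
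Identify $\g$ with its dual, and fix a well-adapted lattice $L_1$, in the sense of \cite{HC99}, containing the annihilator of $2L$.

Howe's Kirillov theory expresses $\widehat T_{\pi,k}(1_{X+L_1})$ in terms of the coadjoint orbits of the representations of $K_k$ occurring in $\pi$. Since $\pi$ is irreducible, each of these representations intertwines with the trivial representation of $K_k$. Hence, by \cite[\S17]{HC99},
\[ \widehat T_{\pi,k}(1_{X+L_1})\neq0\quad\Longrightarrow\quad X\in\Ad(G)L_1+L_1. \]
The set on the right is independent of $(\pi,k)$ and lies within a bounded distance of the nilpotent cone (\cite[\S12]{HC99}). So, for any conic neighborhood of that cone, there is a $t$ independent of $(\pi,k)$ such that $\widehat T_{\pi,k}(1_{X+L_1})=0$ whenever $|X|\geq t$ and $X$ lies outside the neighborhood.

By Howe's finiteness theorem, in the form of \cite[\S11]{HC99}, the invariant distributions with this property, for a small enough neighborhood, have a finite-dimensional space of restrictions to $C_c(\g/L_1)$. Thus the restrictions of the $T_{\pi,k}$ to the annihilator of $L_1$ span a finite-dimensional space. Choose a basis among them. By \eqref{eq LCE}, there is a lattice $\Omega$ on which each basis element is a linear combination of the $\widehat\mu_\OO$. The same then holds for every $T_{\pi,k}$, and linear independence identifies the coefficients.
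\end{proof}

Let $\mathcal U_G$ be the set of elements of $G$ whose eigenvalues are all congruent to $1$ modulo a fixed large power of $\varpi$. For $f\in C_c^\infty(\mathcal U_G)$ and $j\geq0$, define $f_j$ by
\[ f_j(\exp X):=q^{2j\dim G}f(\exp\varpi^{-2j}X). \]
For large $j$, the function $f_j$ is supported in $K_0$, its $L^1$-norm is independent of $j$, and it is bi-invariant under $K_{2j+c}$ by the Campbell-Hausdorff formula. Therefore, for large $j$ and all admissible $\pi$,
\begin{equation}\label{eq trace bound}
|\Theta_\pi(f_j)|\ll_f\dim\pi^{K_{2j+c}}.
\end{equation}
If $\pi$ is irreducible and $\pi^{K_k}\neq0$, then Lemma \ref{lem uniform LCE} gives
\begin{equation}\label{eq polynomial}
\Theta_\pi(f_j)=\sum_\OO c_\OO(\pi)\,\widehat\mu_\OO(f\circ\exp)\,q^{j\dim\OO}\qquad(2j\geq k+c).
\end{equation}
In both formulas $c$ depends on $f$. Let $e_K$ denote the idempotent attached to a compact open subgroup $K$. For large $k$ we have $(e_{K_k})_j=e_{K_{k+2j}}$.

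\section{Local Arthur packets and endoscopy}\label{sec packets}

We regard a local Arthur parameter of $G$ as an $N$-dimensional representation $\psi=\bigoplus_i\rho_i\otimes S_{a_i}\otimes S_{b_i}$, where the $\rho_i$ are irreducible bounded representations of $W_F$. It is symplectic in type $B$, orthogonal of determinant $1$ in type $C$, and orthogonal of determinant $\eta$ in type $D$. Its partition is $\up(\psi)=\bigsqcup_i[b_i^{a_i\dim\rho_i}]$. We apply the notation of \S\ref{sec partitions} to $\psi$ through $\up(\psi)$, so that $d(\psi)=\nu(G)-\delta(\psi)$. Write $\psi=\psi^{\od}\oplus\psi^{\ev}$ according to the parity of $b_i$. Put
\[ D_k(\psi):=\sum_{\pi\in\Pi_\psi}D_k(\pi). \]

The representation $\pi_\psi$ of $\GL_N(F)$ is the irreducible product of the representations attached to the summands of $\psi$. Hence $\ell(\psi\oplus\psi')=\max(\ell(\psi),\ell(\psi'))$. Its wavefront set is the orbit $\up(\psi)^*$, and the corresponding space of degenerate Whittaker functionals is one-dimensional (\cite[\S II.2]{MW87}, \cite{Var14}). So \cite[Theorem 1.2.1]{DGM25} gives
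\begin{equation}\label{eq GL}
D_k(\pi_\psi)\lsh q^{-kA(\psi)}.
\end{equation}
This holds for every local Arthur parameter of $\GL_N(F)$, self-dual or not.

A \emph{splitting} of $\psi$ is a decomposition $\psi=\psi_1\oplus\psi_2$ of the following kind. In types $B$ and $D$, both summands have the same type as $\psi$. In type $C$, the summand $\psi_1$ has type $C$, and $\psi_2$ has type $D$ and determinant $1$. A splitting determines an endoscopic group $H=H_1\times H_2$, and an element $s$ of the centralizer of $\psi$ which acts by $1$ on $\psi_1$ and by $-1$ on $\psi_2$. The splitting $\psi^{\od}\oplus\psi^{\ev}$ gives Arthur's element $s_\psi$.

We use the following facts from \cite[Theorems 1.5.1 and 2.2.1, \S2.4, \S7.1]{Art13} and \cite{AGIKMS}.
\begin{enumerate}
\item[(A1)] The distribution $S_\psi:=\sum_{\pi\in\Pi_\psi}\langle s_\psi,\pi\rangle\Theta_\pi$ is stable, and its twisted transfer to $\GL_N(F)$ is the twisted character of $\pi_\psi$. If $\psi$ is pure, then $s_\psi$ is central, so $S_\psi=\sum_\pi\Theta_\pi$.
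\item[(A2)] For a splitting of $\psi$ and a transfer $f^H$ of $f$,
\[ \sum_{\pi\in\Pi_\psi}\langle s_\psi s,\pi\rangle\Theta_\pi(f)=(S_{\psi_1}\otimes S_{\psi_2})(f^H). \]
\item[(A3)] If $\psi=\xi\oplus\psi_0\oplus\xi^\vee$, then $\bigoplus_{\pi\in\Pi_\psi}\pi=\bigoplus_{\pi_0\in\Pi_{\psi_0}}\pi_\xi\rtimes\pi_0$, compatibly with the pairings. In particular, $D_k(\psi)=D_k(\pi_\xi)D_k(\psi_0)$.
\item[(A4)] If $\sigma$ is tempered, then $\widehat\sigma\in\Pi_\psi$, where $\psi$ is obtained from $\phi_\sigma$ by moving its $\SL_2(\BC)$ to the Arthur-$\SL_2(\BC)$.
\end{enumerate}

Near the identity, transfer factors are invariant under dilation of the Lie algebra by squares (\cite[\S2.3]{Wal97}). A normalized orbital integral of $f_j$ at $\exp X$ is $q^{2j(\dim G-\nu(G))}$ times that of $f$ at $\exp\varpi^{-2j}X$. Since $G$ and $H$ have the same rank, we get the following principle, as in \cite[\S3.2]{Fer07}. If $f\in C_c^\infty(\mathcal U_G)$ has transfer $f^H\in C_c^\infty(\mathcal U_H)$, then
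\begin{equation}\label{eq scaling}
f_j\ \text{ has transfer }\ q^{2j(\nu(G)-\nu(H))}(f^H)_j.
\end{equation}
This also holds if $G$ is replaced by an inner form. Any matching pair may be multiplied by the characteristic functions of $\mathcal U_G$ and $\mathcal U_H$.

Fix a large integer $k_0$, which will serve for all the groups that occur. The following lemma replaces the fundamental lemma for congruence subgroups, which is not available for small $p$ or ramified $H$. It is proved in \S\ref{sec key}.

\begin{lemma}\label{lem key}
There is an $f\in C_c^\infty(\mathcal U_G)$ with the following property. For every $j\geq0$ and every splitting $\psi=\psi_1\oplus\psi_2$ in which $\psi_1$ and $\psi_2$ are each pure,
\[ \sum_{\pi\in\Pi_\psi}\langle s_\psi s,\pi\rangle\Theta_\pi(f_j)=q^{2j\nu(G)}D_{k_0+2j}(\psi_1)\,D_{k_0+2j}(\psi_2). \]
\end{lemma}

\begin{prop}\label{prop inequalities}\
\begin{enumerate}
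\item[(a)] For a splitting with $\psi_1$ and $\psi_2$ each pure, $D_k(\psi_1)D_k(\psi_2)\lsh D_k(\psi)$.
\item[(b)] For any splitting and large $k$,
\[ |(S_{\psi_1}\otimes S_{\psi_2})(e_{K_k}^H)|\ll q^{k\nu(G)}D_{k+c}(\psi_1)D_{k+c}(\psi_2). \]
The same holds for the transfer of $e_{K_k}$ from a pure inner form of $G$.
\item[(c)] We have $D_k(\psi)\lsh D_k(\psi^{\od})D_k(\psi^{\ev})\lsh D_k(\psi)$.
\end{enumerate}
\end{prop}
\begin{proof}
For Part (a), apply \eqref{eq trace bound} to the left hand side in Lemma \ref{lem key}, and use $D_k\ll D_{k+1}$. For Part (b), choose transfers of $e_{K_{k_0}}$ and $e_{K_{k_0+1}}$ supported in $\mathcal U_H$. Then apply \eqref{eq scaling}, followed by \eqref{eq trace bound} on $H$. For Part (c), take $s=s_\psi$ in (A2), so that all the signs are $1$. The first inequality then follows from Part (b), and the second is a case of Part (a).
\end{proof}

\section{Comparison with general linear groups}\label{sec twisted}

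Let $\theta$ be the pinned outer involution of $\GL_N$. Its fixed Lie algebra $\g_\theta$ is $\mathfrak{sp}_N$ for even $N$, and the split $\mathfrak{so}_N$ for odd $N$. Let $\Theta^\theta_\psi$ be the twisted character of $\pi_\psi$.

For small regular $X\in\g_\theta$, the norms of $\exp(X)\theta$ in $G$ are the elements $\exp Y$ such that $Y\in\g$ has the same nonzero eigenvalues as $2X$. Every small $Y$ in general position arises in this way. In types $B$ and $C$, these $Y$ form one stable class, and the transfer factor is $1$. In type $D$, they form either no stable class or two. The two are exchanged by the outer automorphism and have the same transfer factor. Thus (A1) says that
\begin{equation}\label{eq twisted}
|D_{\g_\theta}(X)|^{1/2}\,\Theta_\psi^\theta(\exp(X)\theta)=u(X)\,|D_\g(Y)|^{1/2}\,S_\psi(\exp Y).
\end{equation}
Here $D_\g$ is the Weyl discriminant, $|u(X)|$ is a nonzero constant, and $u$ itself is constant in types $B$ and $C$. The left hand side vanishes if there is no $Y$.

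\begin{prop}\label{prop asymptotic}
Let $\psi$ be pure. Then the limit
\[ a(\psi):=\lim_{j\to\infty}q^{2j\delta(\psi)}D_{k_0+2j}(\psi) \]
exists, and $a(\psi)\gg1$ uniformly in $\psi$.
\end{prop}
\begin{proof}
By \cite{Clo87}, the function $\Theta^\theta_\psi(\exp(X)\theta)$ has an expansion $\sum_{\OO'}c^\theta_{\OO'}\widehat\mu_{\OO'}(X)$ over the nilpotent orbits of $\g_\theta$. We use the twisted form of the M{\oe}glin-Waldspurger theorem, due to Konno for odd $p$ and to Varma in general (\cite{Kon02, Var17}). It gives two statements.
\begin{enumerate}
\item[$\bullet$] A maximal orbit $\OO'$ with $c^\theta_{\OO'}\neq0$ supports a degenerate Whittaker model of $\pi_\psi$. So its partition is at most $\up^*$, where $\up=\up(\psi)$.
\item[$\bullet$] If $\OO'$ has partition $\up^*$, then $c^\theta_{\OO'}$ is a nonzero multiple of the trace of $\theta$ on the corresponding space of functionals. That space is a line, so $c^\theta_{\OO'}\neq0$.
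\end{enumerate}

Orbits of $\g_\theta$ with partition $\up^*$ do exist. Indeed, the multiplicity of $i$ in $\up^*$ is $b_i-b_{i+1}$. As $\up$ is pure, this is even, unless the parts are odd and $i$ is their number. In that case $i\equiv N\pmod 2$, as required.

The function $|D_{\g_\theta}|^{1/2}\widehat\mu_{\OO'}$ is homogeneous under dilation by squares, of degree half the codimension of $\OO'$ in the nilpotent cone. By \eqref{eq centralizer} and Lemma \ref{lem delta}, this degree is $\delta(\psi)$ when $\OO'$ has partition $\up^*$. So $\delta(\psi)$ is the lowest degree occurring on the left of \eqref{eq twisted}. Comparing absolute values along $t^2X$ as $t\to0$, we see that it is also the lowest degree on the right.

Now $S_\psi=\sum_\pi\Theta_\pi$, and the leading coefficients of the $\Theta_\pi$ are positive, so they do not cancel. Hence the largest dimension of an orbit $\OO$ with $c_\OO(\pi)\neq0$ for some $\pi\in\Pi_\psi$ is $2d(\psi)$. By \eqref{eq polynomial}, the limit $a(\psi)$ is a fixed positive multiple of
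\[ \sum_{\pi\in\Pi_\psi}\ \sum_{\dim\OO=2d(\psi)}c_\OO(\pi)\,\widehat\mu_\OO(e_{K_{k_0}}\circ\exp). \]
The coefficients here are nonnegative integers, not all zero. The finitely many numbers $\widehat\mu_\OO(e_{K_{k_0}}\circ\exp)$ are positive, being the $\mu_\OO$-volumes of a lattice. This proves the proposition.
\end{proof}

\begin{lemma}\label{lem level C}
Let $\psi$ be pure of type $C$. If $D_k(\psi)\neq0$, then $\ell(\psi)\leq k+c$.
\end{lemma}
\begin{proof}
We may assume that $k$ is large. By the nonstandard transfer between $\mathfrak{sp}_{N-1}$ and $\mathfrak{so}_N$ (\cite[\S1.8]{Wal08}), there is a $\varphi\in C_c^\infty(\g_\theta)$ whose normalized stable orbital integral at $X$ equals that of $1_L$ at $Y$. By \eqref{eq twisted} and the Weyl integration formula, $D_k(\psi)$ is a nonzero multiple of
\[ \int_{\g_\theta}\varphi(\varpi^{-k}X)\,\Theta^\theta_\psi(\exp(X)\theta)\,dX. \]

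The map $(g,X)\mapsto g\exp(X)\theta g^{-1}$ is a submersion on a fixed compact open neighborhood $\mathcal K\times\mathcal L$ of $(1,0)$. The integral above is the twisted trace of $\pi_\psi$ at the push-forward of $\varphi(\varpi^{-k}X)\,dg\,dX$, where $dg$ has mass one on $\mathcal K$. This density is constant on balls of radius $q^{-k-c}$. In finitely many fixed analytic charts the submersion is a projection, and the absolute values of the Jacobians are locally constant. So the push-forward is invariant under $K_{k+c}$, after enlarging $c$. Its twisted trace is nonzero, and hence $\pi_\psi^{K_{k+c}}\neq0$.
\end{proof}

\section{Proofs of the main local results}\label{sec proofs}

\subsection{Doubling}
Let $\psi$ be pure. Put $\psi^\dagger:=\psi$ in types $B$ and $D$, and $\psi^\dagger:=\psi\oplus1$ in type $C$. Then $\psi\oplus\psi^\dagger$ is a splitting of a parameter of the split group $G'=\SO_{2N+1}(F)$, $\SO_{2N}(F)$ or $\Sp_{2N}(F)$, respectively. By (A3), its packet consists of the constituents of $\pi_\psi\rtimes1$.

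\begin{prop}\label{prop doubling}
Let $\psi$ be pure.
\begin{enumerate}
\item[(a)] We have $D_k(\psi)D_k(\psi^\dagger)\lsh D_k(\pi_\psi)$.
\item[(b)] If $k\geq\ell(\psi)+c$, then $D_k(\psi)D_k(\psi^\dagger)\gg q^{-k(\delta(\psi)+\delta(\psi^\dagger))}$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from Proposition \ref{prop inequalities}(a) and (A3).

For Part (b), put $\nu'=\nu(G')$. Every constituent of $\pi_\psi\rtimes1$ has a nonzero $K_{\ell(\psi)}$-fixed vector, by the result of \cite{BD84} recalled in \S\ref{sec groups}. Apply Lemma \ref{lem key} and \eqref{eq polynomial} on $G'$. We obtain a polynomial $P$ of degree at most $\nu'$ such that
\[ q^{2j\nu'}D_{k_0+2j}(\psi)D_{k_0+2j}(\psi^\dagger)=P(q^{2j})\qquad(2j\geq\ell(\psi)+c). \]
Let $j\to\infty$. By Proposition \ref{prop asymptotic}, $P$ has degree $m=\nu'-\delta(\psi)-\delta(\psi^\dagger)$ and leading coefficient $a(\ps{}i)a(\psi^\dagger)\gg1$.

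For any $t>0$, Lagrange interpolation for the polynomial $x\mapsto P(tx)$ at the fixed nodes $1,q^2,\ldots,q^{2\nu'}$ gives
\[ t^m\ll\max_{0\leq i\leq\nu'}|P(tq^{2i})|. \]
Take $t=q^{2j}$ with $k-1\leq k_0+2j+2\nu'\leq k$. The claim follows from $D_{k'}\ll D_{k'+1}$.
\end{proof}

\subsection{A finiteness statement}

\begin{lemma}\label{lem finite}
For each odd $m$, the group $W_F$ has finitely many irreducible self-dual representations of dimension $m$.
\end{lemma}
\begin{proof}
Such a representation has determinant of finite order. So its image is finite, and it is solvable. By a theorem of Gow (\cite{Gow75}), a real-valued irreducible character of odd degree of a finite solvable group is induced from a character with values in $\{\pm1\}$. Finally, $F$ has finitely many extensions of degree at most $2m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main packet}}
In terms of $D_k$, we have to prove:
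\begin{enumerate}
\item[(i)] $D_k(\psi)=0$ for $k<\ell(\psi)-c$;
\item[(ii)] $D_k(\psi)\lsh q^{-k\delta(\psi)}$;
\item[(iii)] $D_k(\psi)\gg_\epsilon q^{-k(\delta(\psi)+\epsilon)}$ for $k\geq\ell(\psi)+c$.
\end{enumerate}
By Proposition \ref{prop inequalities}(c) and Corollary \ref{cor delta}(a), we may assume that $\psi$ is pure.

First, suppose that $G$ is of type $B$ or $D$. Then $\psi^\dagger=\psi$, so (i) and (iii) are given by Parts (a) and (b) of Proposition \ref{prop doubling}.

To prove (ii), write $\psi=\psi_0\oplus\psi'$, where $\psi_0$ is the sum of those $\rho_i\otimes S_{a_i}\otimes S_{b_i}$ for which $\rho_i$ is self-dual of odd dimension. In $\psi'$, each $\rho_i$ either has even dimension or occurs together with its distinct dual. So all multiplicities in $\up(\psi')$ are even, and $\psi_0$ and $\psi'$ are pure parameters of the same type as $\psi$. Corollary \ref{cor delta}(b) gives
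\[ \delta(\psi)=\delta(\psi_0)+\delta(\psi'),\qquad A(\psi')=2\delta(\psi'). \]
By Lemma \ref{lem finite}, there are only finitely many possibilities for $\psi_0$. Hence Proposition \ref{prop asymptotic} gives $D_k(\psi_0)\ll q^{-k\delta(\psi_0)}$ with a uniform constant. Now apply Proposition \ref{prop inequalities}(a) to the splitting $\psi\oplus\psi'$. Using (A3) and \eqref{eq GL}, we get
\begin{equation}\label{eq partner}
D_k(\psi)D_k(\psi')\lsh D_k(\psi\oplus\psi')=D_k(\pi_{\psi'})D_k(\psi_0)\lsh q^{-k(2\delta(\psi')+\delta(\psi_0))}.
\end{equation}
Suppose that $D_k(\psi)\neq0$. By (i), we have $\ell(\psi')\leq\ell(\psi)\leq k+c$. So (iii) applies to $\psi'$ at a level $k'=k+c'$, with $c'$ fixed. Dividing \eqref{eq partner} at level $k'$ by this lower bound, we obtain
\[ D_k(\psi)\ll D_{k'}(\psi)\ll_\epsilon q^{-k(\delta(\psi')+\delta(\psi_0)-\epsilon)}. \]
This is (ii).

Next, suppose that $G$ is of type $C$. Then (i) is Lemma \ref{lem level C}. The parameter $\psi^\dagger$ is of type $D$, so the theorem is known for it. We have $\ell(\psi^\dagger)=\ell(\psi)$, and $\delta(\psi)+\delta(\psi^\dagger)=A(\psi)$ by Corollary \ref{cor delta}(c). Proposition \ref{prop doubling}(a) and \eqref{eq GL} give
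\[ D_k(\psi)D_k(\psi^\dagger)\lsh q^{-k(\delta(\psi)+\delta(\psi^\dagger))}. \]
Using (i) as before, we divide by the lower bound for $\psi^\dagger$ and obtain (ii). Dividing Proposition \ref{prop doubling}(b) by the upper bound for $\psi^\dagger$, we obtain (iii). This completes the proof of the theorem. \qed

\subsection{Proof of Theorem \ref{thm main irr}}
We follow the reduction in \cite[\S9.1]{HLLS24}. Write the standard module of $\widehat\pi$ as
\[ \St(\rho_1,a_1)|\cdot|^{x_1}\times\cdots\times\St(\rho_r,a_r)|\cdot|^{x_r}\rtimes\sigma, \]
where $\sigma$ is tempered and $\rho_i$ is a unitary supercuspidal representation of $\GL_{n_i}(F)$. The Aubert-Zelevinsky involution commutes with induction in the Grothendieck group (\cite{Aub95}). So $\pi$ is a subquotient of
\[ \Speh(\rho_1,a_1)|\cdot|^{x_1}\times\cdots\times\Speh(\rho_r,a_r)|\cdot|^{x_r}\rtimes\widehat\sigma, \]
where $\Speh(\rho_i,a_i)$ is attached to the parameter $\rho_i\otimes S_1\otimes S_{a_i}$. Let $\psi$ be the parameter of $\widehat\sigma$ given by (A4). By Lemma \ref{lem induction}, \eqref{eq GL} and Theorem \ref{thm main packet}(ii),
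\[ D_k(\pi)\lsh q^{-k\delta},\qquad \delta=\delta(\psi)+\sum_i n_i\,\frac{a_i(a_i-1)}2. \]
The partition of $\phi_{\widehat\pi}$ is $\up(\psi)\sqcup\bigsqcup_i[a_i^{2n_i}]$. By the first claim of Lemma \ref{lem delta}, we have $\delta=\nu(G)-d(\pi)$. \qed

\subsection{Proof of Corollary \ref{cor coeff}}
By linear independence, we can choose $f\in C_c^\infty(\mathcal U_G)$ such that $\widehat\mu_{\OO'}(f\circ\exp)$ is $1$ for $\OO'=\OO$ and $0$ otherwise. Take the least $j$ with $2j\geq k+c$. Then \eqref{eq polynomial}, \eqref{eq trace bound} and Theorem \ref{thm main irr} give
\[ |c_\OO(\pi)|\,q^{j\dim\OO}=|\Theta_\pi(f_j)|\ll_\epsilon q^{k(d(\pi)+\epsilon)}. \]
This is the required bound. \qed

\section{Failure of the bound by the Gelfand-Kirillov dimension}\label{sec false}

In this section, we prove Proposition \ref{prop false}. Let $G=\Sp_{2n}(F)$ with $n\geq2$, and put $\nu=\nu(G)$. Let $x$ be a vertex of the building whose reductive quotient is $\Sp_2\times\Sp_{2n-2}$. Let $T$ be an unramified anisotropic maximal torus attached to $x$.

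As $p$ is large, for each integer $r\geq1$ the torus $T$ has a character of depth $r$ which is regular in the sense required in \cite{DR10}. The associated very cuspidal representation $\pi_r$ is compactly induced from a representation $\kappa_r$ of $TG_{x,r/2}$ which is trivial on $G_{x,r+}$. DeBacker and Reeder (\cite{DR10}) proved that such a representation can be generic only if $x$ is hyperspecial. Our vertex is not special. So $\pi_r$ is not generic for any Whittaker datum, and $d_{GK}(\pi_r)\leq\nu-1$ by \cite{MW87}.

On the other hand, $G_{x,r+}$ is normal in $G_{x,0}$. So it acts trivially on the subspace of $\pi_r$ induced from $\kappa_r$ to $G_{x,0}$. Since $K_{r+c}\subset G_{x,r+}$, we get
\[ \dim\pi_r^{K_{r+c}}\geq[G_{x,0}:TG_{x,r/2}]\gg q^{r(\dim G-n)/2}=q^{r\nu}. \]
Letting $r\to\infty$ contradicts Conjecture \ref{conj DGM} for every $\epsilon<1$. \qed

Note that $\widehat\pi_r=\pi_r$ here, and Theorem \ref{thm main irr} forces $d(\pi_r)=\nu$ for large $r$. Near its own level, $\pi_r$ is as large as a generic representation.

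\section{Multiplicities in congruence towers}\label{sec global}

\subsection{Proof of Theorem \ref{thm global}}
Enlarging $S$ and multiplying $\fn$ by a fixed ideal only increases the multiplicity. So we may assume that $K(\fn)$ is hyperspecial outside $S$, and that the exponent $k_v$ of $\fn$ is large for every $v\in S$.

Choose $f_\infty$, invariant under the outer automorphisms, whose trace is $1$ on $\pi_\infty$ and its outer conjugates and is $0$ on the other irreducible representations with these infinitesimal characters. Put $f=f_\infty e_{K(\fn)}$. Consider the terms with these infinitesimal characters in the discrete part of the trace formula. They are regular, so proper Levi subgroups do not contribute. The stabilization and the stable multiplicity formula (\cite[\S\S3.2--3.3, Theorem 4.1.2]{Art13}) give
\begin{equation}\label{eq stable}
m(\pi_\infty,\fn)\ll\sum_H\sum_{(\psi_1,\psi_2)}|(S_{\psi_1}\otimes S_{\psi_2})(f^H)|.
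\end{equation}
Here $H$ runs over the finitely many elliptic endoscopic groups unramified outside $S$. The parameter $\psi=\psi_1\boxplus\psi_2=\boxplus_j\,\tau_j[b_j]$ has the given infinitesimal character, and each $\tau_j$ is a self-dual cuspidal representation of some $\GL_{a_j}$, unramified outside $S$. By regularity, each $\tau_j[b_j]$ has the same type as the dual group. Each $\psi$ comes from boundedly many pairs $(\psi_1,\psi_2)$.

At a real place $w$, the representation $\tau_{j,w}$ is generic and unitary, and its infinitesimal character has entries in $\frac12\Z$. So it is tempered, and $\psi_w$ is one of finitely many Adams-Johnson parameters. By \cite{AMR18} and \cite[Theorem 2.21]{AJ87}, the transfer of its stable character to $\dot G(\dot F_w)$ is a combination of the members of the Adams-Johnson packet. Thus the archimedean factor in \eqref{eq stable} is bounded, and it vanishes unless $\up(\psi)\in\mathcal P(\pi_\infty)$.

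At $v\in S$, the restriction of $\psi_v$ to the Weil group is not known to be bounded. Its packet is defined by induction, and removing the real exponents is an unramified twist of the inducing data. This changes neither the dimensions of fixed vectors nor the traces of functions supported on compact elements. So the local results apply. By Proposition \ref{prop inequalities}(b), Theorem \ref{thm main packet}(ii) and Corollary \ref{cor delta}(b), the product of the factors at $S$ is
\[ \ll_\epsilon N(\fn)^{\nu(\dot G)-\delta(\psi_1)-\delta(\psi_2)+\epsilon}\leq N(\fn)^{\frac12\dim d_{BV}(\up(\psi))+\epsilon}. \]
By Theorem \ref{thm main packet}(i), this product vanishes unless each $\tau_{j,v}$ has a nonzero $K_{k_v+c}$-fixed vector.

It remains to count the $\tau=\tau_j$ with this property. There are finitely many choices of central character and of archimedean components, and we fix them. After twisting by its central character if $a_j$ is odd, $\tau$ is a simple generic parameter of a fixed quasi-split classical group $G_j$. Its infinitesimal character is regular and integral for $G_j$.

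Every member of the global packet of $\tau$ occurs in the discrete spectrum (\cite[Theorem 1.5.2]{Art13}). Its archimedean component is tempered, so it is cuspidal (\cite{Wall84}), and it is cohomological (\cite{Sal99}). Cuspidal cohomology injects into the cohomology of the locally symmetric space (\cite{Bor81}). At level $\fn\fn_0$, with $\fn_0$ fixed, this space is a cover of degree $\ll N(\fn)^{\dim G_j}$ of a space with the homotopy type of a fixed finite complex. So its cohomology has dimension $\ll N(\fn)^{\dim G_j}$.

By Theorem \ref{thm main packet}(iii), for a suitable $\fn_0$ each $\tau$ contributes $\gg_\epsilon N(\fn)^{\nu(G_j)-\epsilon}$ to this dimension. Hence the number of $\tau$ is $\ll_\epsilon N(\fn)^{\dim G_j-\nu(G_j)+\epsilon}$. Finally, $\prod_j\widehat G_j$ embeds in the centralizer of the Arthur-$\SL_2(\BC)$, so
\[ \sum_j(\dim G_j-\nu(G_j))\leq r(\up(\psi)). \]
Substituting these bounds in \eqref{eq stable} proves the theorem. \qed

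\subsection{Proof of Corollary \ref{cor Betti}}
Put $b=n-2i\geq2$, and let $N\in\{n,n+1\}$ be even. By Matsushima's formula, it suffices to bound $m(\pi_\infty,\fn)$ when $\pi_\infty$ has cohomology in degree $i$. By \cite{VZ84}, any realization of its noncompact component as a module $A_{\mathfrak q}$ has a Levi subgroup with noncompact factor $\SO(b,1)$. So each $\up\in\mathcal P(\pi_\infty)$ has a part equal to $b$, and $\up\geq[b,1^{N-b}]$. Since $d_{BV}$ reverses order, Lemma \ref{lem delta} gives
\[ \tfrac12\dim d_{BV}(\up)\leq\lfloor n^2/4\rfloor-\lfloor b^2/4\rfloor=i(n-i). \]

The centralizer of the $\SL_2(\BC)$ is, up to finite index, a product of groups $\mathrm O_m$ and $\Sp_m$, where $m$ runs over the multiplicities of the parts. A Borel subgroup of either group has dimension at most $\beta(m):=\lfloor m/2\rfloor(\lfloor m/2\rfloor+1)$, and $\beta$ is nondecreasing and superadditive. If $b$ has multiplicity one, the remaining parts number at most $N-b$. Otherwise $\up$ has at most $N-2(b-1)\leq N-b$ parts. In both cases $r(\up)\leq\beta(N-b)=i(i+1)$.

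Thus $R\leq i(n+1)$. Since $\mathrm{vol}(X(\fn))\asymp N(\fn)^{n(n+1)/2}$, the corollary follows. \qed

\section{\texorpdfstring{Proof of Lemma \ref{lem key}}{Proof of the key lemma}}\label{sec key}

For an $L$-parameter $\phi$ of $G$ and an element $x$ of its component group, put
\[ \Theta(\phi,x):=\sum_{\pi\in\Pi_\phi}\langle x,\pi\rangle\,[M(\pi)],\qquad D(\phi):=\sum_{\pi\in\Pi_\phi}D_{k_0}(M(\pi)), \]
where $M(\pi)$ is the standard module of $\pi$. By the Langlands classification and the local Langlands correspondence, the $\Theta(\phi,x)$ form a basis of the complexified Grothendieck group, taken modulo outer conjugation in type $D$. If $\xi$ is an $L$-parameter of a general linear group, with standard module $M(\xi)$, then (A3) and Lemma \ref{lem induction} give
\begin{equation}\label{eq compatible}
\begin{aligned}
M(\xi)\rtimes\Theta(\phi,x)&=\Theta(\xi\oplus\phi\oplus\xi^\vee,x),\\
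D(\xi\oplus\phi\oplus\xi^\vee)&=D_{k_0}(M(\xi))\,D(\phi).
\end{aligned}
\end{equation}

We define a linear form $\lambda$ on the Grothendieck group. Choose a representative $s$ of $x$ with $s^2=1$, and let $\phi_1$ and $\phi_2$ be its eigenspaces for $1$ and $-1$. Put
\[ \lambda(\Theta(\phi,x)):=D(\phi_1)D(\phi_2), \]
except that we put $\lambda(\Theta(\phi,x)):=0$ in type $C$ when $\det\phi_2\neq1$.

This does not depend on $s$. Indeed, the centralizer of $\phi$ is built from general linear, symplectic and orthogonal groups. So another choice of $s$ moves summands of the form $\xi\oplus\xi^\vee$ between $\phi_1$ and $\phi_2$, and in types $B$ and $D$ it may also exchange $\phi_1$ and $\phi_2$. These operations preserve determinants, and by \eqref{eq compatible} they preserve $D(\phi_1)D(\phi_2)$.

Again by \eqref{eq compatible}, the forms $\lambda$ for the groups in a Witt tower satisfy
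\[ \lambda(\tau\rtimes\sigma)=D_{k_0}(\tau)\lambda(\sigma) \]
for all virtual representations $\tau$ and $\sigma$. So $\lambda$ is constant on each family induced from the unramified twists of a representation of a Levi subgroup.

Only finitely many Bernstein components have nonzero $K_{k_0}$-fixed vectors. Hence $D(\phi_1)D(\phi_2)\neq0$ confines $\phi$ to finitely many families under unramified twisting. The standard modules of these families lie in finitely many Bernstein components of $G$, and $\lambda$ vanishes on all the others. By the trace Paley-Wiener theorem (\cite{BDK86}), there is an $f\in C_c^\infty(G)$ with $\lambda(\pi)=\Theta_\pi(f)$ for all $\pi$. In type $D$, we average $f$ under the outer automorphism.

Now let $H=H_1\times H_2$ be the group of a splitting, and put
\[ \overline e_k:=\frac{e_{K_k}}{|B_H\backslash H/K_k|}\in C_c^\infty(H). \]
By (A2) and the definition of $\lambda$, the functions $f^H$ and $\overline e_{k_0}$ take the same value under every stable tempered character of $H$. These characters determine the stable orbital integrals of a function invariant under the outer automorphisms (\cite[\S\S2.1--2.2]{Art13}). So $\overline e_{k_0}$ is a transfer of $f$.

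Since $\overline e_{k_0}$ is supported in $\mathcal U_H$, we may replace $f$ by $1_{\mathcal U_G}f$. We have $(\overline e_{k_0})_j=q^{2j\nu(H)}\overline e_{k_0+2j}$. By \eqref{eq scaling}, the function $f_j$ therefore has transfer $q^{2j\nu(G)}\overline e_{k_0+2j}$. Finally, if $\psi_1$ and $\psi_2$ are pure, then (A1) gives
\[ (S_{\psi_1}\otimes S_{\psi_2})(\overline e_k)=D_k(\psi_1)D_k(\psi_2). \]
The lemma now follows from (A2). \qed

\end{document}
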